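\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title{Self-similar pinch-off for the Muskat problem in the stable regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
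We construct finite-time singularities for the three-dimensional two-phase Muskat problem without surface tension, with the Rayleigh--Taylor condition valid up to the singular time. For every large viscosity ratio, there are exact self-similar solutions in which a neck of the less viscous fluid closes at the vertex of a double cone. The velocity vanishes at infinity and remains bounded away from the singular point.
\end{abstract}

\maketitle

\section{Introduction}

In the Muskat problem, two immiscible fluids fill a porous medium and move according to Darcy's law. Let a surface $\Sigma(t)\subset\R^3$ separate an inner fluid, of viscosity $\mu_i=1/\Lambda$, from an outer fluid, of viscosity $\mu_o=1$, where $\Lambda>1$. Denote by $n$ the unit normal pointing into the outer fluid and by $V$ the normal velocity of $\Sigma(t)$. The equations are
\begin{equation}\label{Muskat}
\left\{
\begin{aligned}
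&\mu u=-\nabla p,\qquad \dv u=0 &&\text{in }\R^3\setminus\Sigma(t),\\
&p_i=p_o,\qquad u_i\cdot n=u_o\cdot n=V &&\text{on }\Sigma(t).
\end{aligned}
\right.
\end{equation}
Since the viscosities differ, this system also covers fluids of densities $\rho_i,\rho_o$ in a gravity field $g$. It suffices to use the frame moving with velocity $g(\rho_o-\rho_i)/(\mu_o-\mu_i)$ and to add a linear function to $p$. The problem is parabolic when the Rayleigh--Taylor condition
\begin{equation}\label{RT}
\mathfrak a:=(\nabla p_o-\nabla p_i)\cdot n=-(1-\Lambda^{-1})V>0
\end{equation}
holds, that is, when the more viscous fluid advances. This is the stable regime. The system \eqref{Muskat} is invariant under dilations of space and under changes of the time variable. A geometric quantity, such as a slope, is called critical if dilations leave it unchanged.

This paper concerns a question raised by the critical Cauchy theory. Can a solution concentrate at a point in finite time, while it stays in the stable regime and its shape stays under scale-invariant control? We show that it can.

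Let us first recall what is known. Under \eqref{RT}, the problem is locally well-posed for smooth surfaces \cite{CCG} and for graphs in all subcritical Sobolev spaces \cite{NP,MP}. For equal viscosities, Alazard and Nguyen \cite{AN2} solved the two-dimensional Cauchy problem for arbitrary data in the critical space $\dot W^{1,\infty}\cap H^{3/2}$. They then removed the Lipschitz assumption \cite{AN3} and treated dimension three \cite{AN4}; see also \cite{CNX}. Critical results with a viscosity jump are proved in \cite{GGPS,Besov}. For large data, the lifespan in such results depends on the profile of the data and not only on its norm. Likewise, the continuation criterion of Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} requires a modulus of continuity for the slope. Thus this theory does not exclude self-similar concentration.

The known singularities have other causes. Those of Siegel, Caflisch and Howison \cite{SCH} occur in the unstable regime. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} found stable solutions which overturn, and smoothness can be lost afterwards \cite{CCFG13}. In the stable regime, the interface can touch itself if one fluid is absent \cite{CCFG16}, and Zlato\v s \cite{Z} proved blow-up for interfaces in contact with an impermeable bottom. When the inner fluid is inviscid, contracting bubbles can break up \cite{EE}; pinch-off of such bubbles in three dimensions is studied formally and numerically in \cite{MDM}. For fluids of equal viscosities, squirt and splash singularities are ruled out in \cite{CG,GS}. The self-similar solutions of \cite{GGNP,Na} run in the opposite direction to ours: they smooth out a corner or a cone.

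We write $(r,\theta,z)$ for the cylindrical coordinates of $X\in\R^3$.

\begin{theorem}\label{main}
There is $\Lambda_0$ such that, for every $\Lambda\ge\Lambda_0$, the system \eqref{Muskat} has a solution on a finite interval $[0,T)$ with the following properties. The inner fluid occupies $\{r<f(t,z)\}$, where $f$ is positive and real-analytic, and $u,p$ are smooth up to the interface from each side.

$i)$ The interface pinches off at time $T$ in a self-similar way:
$$
f(t,z)=\ell(t)R\big(z/\ell(t)\big),\qquad \ell(t)=(T-t)^{\frac1{2-\nu}+o(1)},
$$
for some $\nu\in(0,1/4]$. There are $c_\pm>0$ such that $f(t,z)\to c_\pm|z|$ as $t\to T$, uniformly for $\pm z\ge0$.

$ii)$ One has $|\partial_zf|\le C_0(\Lambda\log\Lambda)^{-1/2}$, with $C_0$ an absolute constant.

$iii)$ The Rayleigh--Taylor condition holds uniformly in time. For some $c>0$,
$$
\mathfrak a(t,X)\ge c\min\big\{|X|^{-3/4},|X|^{-5/4}\big\},\qquad 0\le t<T,\quad X\in\Sigma(t).
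$$

$iv)$ For some $C>0$,
$$
|u(t,X)|\le C\max\big\{|X|^{-3/4},|X|^{-5/4}\big\},\qquad 0\le t<T.
$$
As $t\to T$, the velocity converges locally uniformly off the limiting double cone to a non-zero field, homogeneous of degree $\nu-1$. The volume of inner fluid in the slab $\{|z|<1\}$ decreases at a constant rate.
\end{theorem}

We comment on the meaning and on the limits of this statement.

$\bullet$ To our knowledge, this is the first singularity for two viscous fluids which forms in the stable regime and away from any wall. The curvature and the velocity blow up at the origin, and the inner fluid is cut in two. Since the surfaces $\Sigma(t)$ are dilates of one another, every critical quantity is constant in time.

$\bullet$ The interface is unbounded, and the flow is driven by suction through its two ends. In this geometry the decay of $u$ does not determine the flow, and the suction is part of the construction. Restricted to the unit ball, the solution solves the usual problem in a container with prescribed normal flux on the boundary. By $iv)$, this flux is bounded and has a limit at time $T$. We do not claim that it is smooth in time at $t=T$, nor that the singularity survives perturbations.

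$\bullet$ The interface is a graph over a cylinder and not over a plane. The theorem therefore does not decide whether a graph over a plane can blow up with bounded slope, and it says nothing about equal viscosities.

Theorem~\ref{main} will be deduced from the solution of a stationary problem.

\begin{definition}\label{D:profile}
A profile consists of a surface $\Sigma=\{r=R(z)\}$, with $R>0$, and of a continuous function $\phi$, smooth up to $\Sigma$ from each side, such that $U=\mu^{-1}\nabla\phi$ tends to zero at infinity and satisfies
$$
\dv U=0\quad\text{off }\Sigma,\qquad U_i\cdot n=U_o\cdot n=-X\cdot n\quad\text{on }\Sigma .
$$
\end{definition}

Given a profile and a positive decreasing function $\ell(t)$, the formulas
\begin{equation}\label{ansatz}
\Sigma(t)=\ell\,\Sigma,\qquad u=-\dot\ell\,U(X/\ell),\qquad p=\ell\dot\ell\,\phi(X/\ell)
\end{equation}
define a solution of \eqref{Muskat}. It satisfies \eqref{RT} if $\dot\ell<0$ and $X\cdot n>0$ on $\Sigma$.

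\begin{theorem}\label{T2}
There are $\tau_0>0$ and $\Lambda_0$ such that, for all $\Lambda\ge\Lambda_0$ and $\tau\in[\tau_0/2,\tau_0]$, there is a profile with $R$ real-analytic, $X\cdot n>0$ on $\Sigma$, and
$$
\frac{R'(0)^2}{R(0)R''(0)}=\frac{2\tau^2}{2+\tau^2}\cdot
$$
In particular, each large $\Lambda$ admits a continuum of such profiles, no two of which are dilates of each other.
\end{theorem}

The profiles are slender. Their leading-order description is the slender-body approximation used by Stone, Lister and Brenner \cite{SLB} for dielectric drops with conical ends. In our problem it gives a differential system which degenerates at $z=0$. The resulting solvability condition fails for a symmetric neck. It can be met by letting the inner fluid flow \emph{through} the neck, and $\tau$ measures this flow.

To pass to the exact problem we work with functions holomorphic in a strip, and continue the layer potentials by translating the contour, as is done for analytic interfaces in \cite{SSBF,CCFGL}. The degenerate point is then interior and costs no derivative. Finally, the two ends of the model solution need not grow at the same rate, so the sign \eqref{RT} does not follow by perturbation. We obtain it from the sign of the long-range part of the single-layer potential.

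\section{Proof}

In \S\S\ref{S:red}--\ref{S:RT}, the constants implicit in $\les$ and $\asymp$ are absolute. The parameter $\eps>0$ is small, and $N=\log(1/\eps)$.

\subsection{The integral equations}\label{S:red}
We parametrize the meridian of $\Sigma$ by
$$
r=\eps a(\xi),\qquad z=Z(\xi),\qquad\text{with}\quad Z'=a>0,\quad Z(0)=0,\quad a(0)=1 .
$$
Set $q=a'/a$ and $\sigma=a^2-Za'$. Then
\begin{equation}\label{geom}
R'=\eps q,\qquad RR''=\eps^2q',\qquad X\cdot n\dd S=\eps^2a\sigma\dd\xi\dd\theta .
\end{equation}
For a function $f$ we write $\tilde f=f(\xi+\eta)$, with $\eta\in\R$. Given $L\ge1$, put
$$
d^2=(\tilde Z-Z)^2+\eps^2(\tilde a-a)^2+4\eps^2a\tilde a\sin^2(\theta/2),\qquad d_L^2=L^2+\tilde Z^2+\eps^2\tilde a^2 .
$$
Thus $d$ is the distance between two points of $\Sigma$. Introduce
\begin{align*}
T_0^Lf(\xi)&=\frac1{4\pi N}\int_\R\int_{-\pi}^{\pi}\Big(\frac1d-\frac1{d_L}\Big)\tilde a\tilde f\dd\theta\dd\eta,\\
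T_1f(\xi)&=\frac1{2\pi}\int_\R\int_{-\pi}^{\pi}\frac{\cos\theta}{d}\,\tilde a\tilde f\dd\theta\dd\eta .
\end{align*}
Changing $L$ only adds a constant to $T_0^Lf$. We shall find functions $q,P,Y$ and numbers $\kappa,\eps$ such that
\begin{equation}\label{IE}
T_0^1\sigma=P,\qquad T_1P'=\frac Ya,\qquad Y'=\kappa a\sigma,\qquad \kappa\,\eps^2N=\frac{2\Lambda}{(\Lambda-1)^2}\cdot
\end{equation}
Up to constant factors, $P$ and $Y$ are the traces on $\Sigma$ of the potential and of the stream function. The first equation represents the potential by a sheet of sources, and the second represents the velocity by a vortex sheet. We check in \S\ref{S:back} that \eqref{IE} does produce a profile.

\subsection{Function spaces}
Let $\Pi=\{\xi\in\mathbb C:|\IM\xi|<1/8\}$. For $s=0,1,2$, let $\cH^s$ be the space of holomorphic functions on $\Pi$, real on $\R$, such that
$$
\|f\|_s:=\sup_{|y|<1/8}\|f(\cdot+iy)\|_{H^s(\R)}<\infty .
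$$
By the Paley--Wiener theorem, this norm is equivalent to $\|\langle k\rangle^se^{|k|/8}\hat f\|_{L^2}$, where $\langle k\rangle=(1+|k|^2)^{1/2}$. Let $\cB$ be defined in the same way with the norm $\|f\|_\cB=\|f\|_{L^\infty(\Pi)}+\|f'\|_0$. It is a Banach algebra which contains $\cH^1$ and acts by multiplication on $\cH^0$ and $\cH^1$.

We say that $q$ is \emph{admissible} if $\|q-\tanh\|_\cB\le1/100$. We then set $a=\exp\int_0^\xi q$ and $Z=\int_0^\xi a$. One has
\begin{equation}\label{adm}
|q|\le2,\qquad \Big|\log\frac{a(\xi)}{a(\RE\xi)}\Big|\le\frac14,\qquad \pm q(x)\ge\frac12\quad\text{for }\pm x\ge1 .
\end{equation}
In particular $|\arg a|\le1/4$, which gives
\begin{equation}\label{chord}
|\tilde Z-Z|\asymp\Big|\int_0^\eta|a(\xi+s)|\dd s\Big|,\qquad |\tilde a-a|\les|\tilde Z-Z|,\qquad |a|\asymp1+|Z| .
\end{equation}
For $L\ge2$, the set $\{x\in\R:a(x)\le L\}$ is an interval $[x_-(L),x_+(L)]$ which contains $[-1,1]$. For $L\ge1$ we use the weight
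$$
w_L=(a/L)^{1/4}+(L/a)^{1/4}.
$$
Note that $w_L'/w_L=\frac q4\tanh\big(\frac14\log(a/L)\big)$ is bounded in $\cB$, uniformly in $L$.

\begin{lemma}\label{L:Hardy}
Let $q$ be admissible.

$i)$ If $w=w_1$ or $w=aw_L$, then
$$
\Big\|\frac1w\int_0^\xi wf\Big\|_2\les\|f\|_1,\qquad \Big\|\frac1w\Big\|_2\les\frac1{w(0)}\cdot
$$

$ii)$ If $L\ge2$, then $\|g/w_L\|_1\les|g(x_-(L))|+|g(x_+(L))|+\|g'/w_L\|_1$.
\end{lemma}

\begin{proof}
By \eqref{adm}, $w(x')\les e^{-|x-x'|/8}w(x)$ when $x'$ lies between $0$ and $x$. Integrate from $0$ to $iy$ and then horizontally. Young's inequality and the embedding $\cH^1\subset L^\infty$ give the bounds of $i)$ in $\cH^0$. The function $F=w^{-1}\int_0^\xi wf$ satisfies $F'=f-(w'/w)F$, which yields two more derivatives, and the same argument applies to $1/w$.

For $ii)$, work in each half-strip $\{\pm\RE\xi>0\}$ and integrate $g'$ from $x_\pm(L)$. There $w_L(x')\les e^{-|x-x'|/8}w_L(x)$ when $x'$ lies between $x_\pm(L)$ and $x$.
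\end{proof}

\subsection{Estimates for the layer potentials}
Let $I_j,K_j$ be the modified Bessel functions. We need the following classical facts \cite[Chapter 10]{DLMF}. For $j=0,1$ and $x>0$,
\begin{equation}\label{Graf}
\frac1{2\pi}\int_{-\pi}^\pi K_0\big(2x|\sin(\theta/2)|\big)\cos(j\theta)\dd\theta=I_j(x)K_j(x)>0 .
\end{equation}
Moreover $I_jK_j(x)\sim1/(2x)$ as $x\to\infty$, while $I_0K_0(x)=\log(1/x)+O(1)$ and $2I_1K_1(x)=1+O(x)$ as $x\to0$. Define
$$
M_0(k)=\frac1N(I_0K_0)\big(\eps\max\{1,|k|\}\big),\qquad M_1(k)=2(I_1K_1)\big(\eps\max\{1,|k|\}\big).
$$

\begin{proposition}\label{P:layer}
Let $q$ be admissible and $L\ge1$. Write $w=w_L$ and $T_0=T_0^L$. For $j=0,1$ and $F\in\cH^1$,
$$
w^{-1}T_j(wF)=M_j(D)F+\cR_jF,
$$
where
$$
\|\cR_0F\|_1\les N^{-1}\|F\|_1,\qquad \|\cR_1F\|_1\les\eps\|F\|_1,\qquad \|\cR_jF\|_2\les N\|F\|_1 .
$$
\end{proposition}

\begin{proof}
We replace $T_0$ by $2NT_0$ and $M_0$ by $2NM_0$, and assume that $\|F\|_1=1$. It is then enough to bound the remainder by $\eps^j$ in $\cH^1$ and by $N$ in $\cH^2$. All computations are made on a line $\IM\xi=y$ inside $\Pi$, where the functions are smooth, and the bounds are uniform in $y$.

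\smallskip
\emph{Step 1: the kernels.} For $\RE\zeta>0$ and $s>0$, set
\begin{align*}
G_j(\zeta)&=\frac1{2\pi}\int_{-\pi}^\pi\frac{\cos(j\theta)\dd\theta}{(\zeta^2+4\eps^2\sin^2(\theta/2))^{1/2}},\\
\Gamma_j(s)&=\frac{\log(2+\eps/s)}{s+\eps}\Big(\frac\eps{s+\eps}\Big)^{2j},
\end{align*}
and let $\cD=\zeta\partial_\zeta$. We claim that, for $|\arg\zeta|\le\pi/4$ and $m\le2$,
\begin{equation}\label{G}
|\cD^mG_j(\zeta)|\les\Gamma_j(|\zeta|),\qquad \Big|\cD G_j(\zeta)+\frac1{\pi\eps}\Big|+|\cD^2G_j(\zeta)|\les\frac{|\zeta|}{\eps^2}\cdot
\end{equation}
By scaling we may take $\eps=1$. By Cauchy's estimates it suffices to bound $G_j$ and $\cD G_j+1/\pi$ in the sector $|\arg\zeta|\le\pi/3$, where $|\zeta^2+s^2|\asymp|\zeta|^2+s^2$ for real $s$. The bound for $G_j$ is direct; when $j=1$ and $\zeta$ is large, use $\int\cos\theta\dd\theta=0$. For $\cD G_j$ only small $\zeta$ matter. Put $s=2\sin(\theta/2)$, note that $\cos(j\theta)\dd\theta=(1+O(|s|))\dd s$ near $0$, and use $\int_\R\zeta^2(\zeta^2+s^2)^{-3/2}\dd s=2$. This proves \eqref{G}. We also record that
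\begin{equation}\label{Gint}
\int_0^1(s+\eps^2)\Gamma_j(s)\dd s\les\eps^j,\qquad \int_0^1(1+\eps^2s^{-1/2})\Gamma_j(s)\dd s\les N .
\end{equation}

For $\xi\in\Pi$ and real $\eta$, define
$$
\Theta=\frac{\tilde Z-Z}{\eta\,(a\tilde a)^{1/2}}\bigg(1+\eps^2\Big(\frac{\tilde a-a}{\tilde Z-Z}\Big)^2\bigg)^{1/2}.
$$
By \eqref{adm} and \eqref{chord}, $|\arg\Theta|\le\pi/4$. Hence
$$
d=(a\tilde a)^{1/2}\big(\eta^2\Theta^2+4\eps^2\sin^2(\theta/2)\big)^{1/2}
$$
is holomorphic in $\xi$. So is $d_L$: the point $\tilde Z$ lies within $1/6$ of the double sector $|\arg(\pm\zeta)|\le1/4$, so that $\RE d_L^2\asymp L^2+|\tilde a|^2$. The formulas defining $T_j$ thus extend holomorphically to $\Pi$, and
\begin{equation}\label{split}
w^{-1}T_j(wF)=\int_{-1}^1G_j(|\eta|)\tilde F\dd\eta+\int_\R H\tilde F\dd\eta+\int_{-1}^1\rho\,\tilde F\dd\eta,
\end{equation}
where
\begin{align*}
H&=\frac{\tilde w}{w}\,\frac{\tilde a}{2\pi}\int_{-\pi}^\pi\Big(\mathbf 1_{|\eta|>1}\frac{\cos(j\theta)}d-\frac{1-j}{d_L}\Big)\dd\theta,\\
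\rho&=b\,G_j(|\eta|\Theta)-G_j(|\eta|),\qquad b=\frac{\tilde w}w\Big(\frac{\tilde a}a\Big)^{1/2}.
\end{align*}

\smallskip
\emph{Step 2: the convolution.} The first term in \eqref{split} is a Fourier multiplier, with an even symbol $m_j$. By \eqref{Graf}, the Fourier transform of $G_j(|\cdot|)$ on the whole line is $2(I_jK_j)(\eps|k|)$. For $|k|\ge1$, an integration by parts shows that the region $|\eta|>1$ contributes $O(\eps^{2j}/|k|)$. For $|k|\le1$, \eqref{Gint} gives $|m_j(k)-m_j(1)|\les\eps^j$. Hence $|m_j-M_j|\les\eps^j\langle k\rangle^{-1}$, which is sufficient.

\smallskip
\emph{Step 3: the long-range part.} Put $s=\log(|a|/L)$ and $\tilde s=\log(|\tilde a|/L)$, so that $|\tilde w/w|\asymp e^{(|\tilde s|-|s|)/4}$. Let $|\eta|>1$. Then $|d|\asymp|a|+|\tilde a|$ and $|d_L|\asymp L+|\tilde a|$. When $|\tilde a|\gg|a|+L$, we also have $|d-d_L|\les|a|+L$. Therefore
$$
\Big|\frac{\tilde w}w\,\tilde a\Big(\frac1d-\frac1{d_L}\Big)\Big|\les e^{(|\tilde s|-|s|)/4}e^{-\operatorname{dist}(\tilde s,[0,s])}\le e^{-|s-\tilde s|/4},
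$$
where $[0,s]$ is the segment with endpoints $0$ and $s$.

In this step, $\xi$-derivatives are taken with $\xi+\eta$ fixed. The first derivative of $\tilde a/d$ is $O(|a\tilde a/d^2|)=O(e^{-|s-\tilde s|})$. The second obeys the same bound multiplied by $1+|q'(\xi)|$. When $j=1$ we may subtract from $\tilde a/d$ its value at $\theta=0$. The difference is $O(\eps^2e^{-|s-\tilde s|})$, and its derivatives also gain a factor $\eps^2$. For $|\eta|<1$ only the term with $d_L$ is present, and $|s-\tilde s|\les1$. Altogether, for $|\eta|\ne1$,
$$
|H|+|\partial_\xi H|+\frac{|\partial_\xi^2H|}{1+|q'(\xi)|}\les\eps^{2j}e^{-|s-\tilde s|/4}.
$$
By \eqref{adm} and Schur's test, the kernel $e^{-|s-\tilde s|/4}$ is bounded on $L^2$ and on $L^\infty$. We use the second bound for the term containing $q'\in L^2$. The jumps of $H$ at $\eta=\pm1$ add to the first derivative two terms $h_\pm(\xi)F(\xi\pm1)$, with $|h_\pm|+|h_\pm'|\les\eps^{2j}$. So the second term in \eqref{split} is $O(\eps^{2j})$ in $\cH^2$.

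\smallskip
\emph{Step 4: the short-range part.} Now $|\eta|\le1$, and the independent variables are $\xi$ and $\eta$. Since $b=\exp\int_0^\eta(w'/w+q/2)(\xi+s)\dd s$,
\begin{equation}\label{b}
\|b-1\|_\cB\les|\eta|,\qquad \|\partial_\xi b\|_\cB+\|\partial_\eta b\|_\cB\les1 .
\end{equation}
Next, $|\Theta|\asymp1$ and
$$
\Theta^2=\frac a{\tilde a}\Big(\int_0^1\frac{a(\xi+s\eta)}{a(\xi)}\dd s\Big)^2+\eps^2\frac a{\tilde a}\,\omega^2,\qquad \omega=\frac{\tilde a-a}{\eta a}=\int_0^1\frac{(aq)(\xi+s\eta)}{a(\xi)}\dd s .
$$
The first term of $\Theta^2$ satisfies the same bounds \eqref{b} as $b$. As for $\omega$, we have $\|\omega\|_\cB\les1$, $|\partial_\xi\omega|+|\partial_\eta\omega|\les|\eta|^{-1/2}$, and
$$
\partial_\xi^2\omega=\frac{\tilde a}a\Big(\frac{(\tilde q-q)^2}\eta+\frac{\tilde q'-q'}\eta\Big).
$$
Set $\lambda=\log\Theta$ and $\beta=1+\eps^2|\eta|^{-1/2}$. It follows that
\begin{equation}\label{lambda}
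\begin{gathered}
\|\lambda\|_\cB\les|\eta|+\eps^2,\qquad |\partial_\xi\lambda|+|\partial_\eta\lambda|\les\beta,\\
\Big\|\partial_\xi^2\lambda-\frac{\eps^2\omega}{\Theta^2}\,\frac{\tilde q'-q'}\eta\Big\|_{L^2_\xi}\les\beta .
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{ftc}
\cD^mG_j(|\eta|\Theta)-\cD^mG_j(|\eta|)=\lambda\int_0^1(\cD^{m+1}G_j)(|\eta|e^{s\lambda})\dd s .
\end{equation}
With \eqref{G}, \eqref{b} and \eqref{lambda}, this gives $\|\rho\|_\cB\les(|\eta|+\eps^2)\Gamma_j(|\eta|)$. By \eqref{Gint}, the last term in \eqref{split} is $O(\eps^j)$ in $\cH^1$.

It remains to bound in $L^2$ its second derivative,
$$
\int_{-1}^1\big(\rho\,\tilde F''+2\partial_\xi\rho\,\tilde F'+\partial_\xi^2\rho\,\tilde F\big)\dd\eta .
$$
By \eqref{G} and \eqref{ftc}, $\rho$ is continuous at $\eta=0$. Moreover
\begin{align*}
\partial_\eta\rho={}&\partial_\eta b\,G_j(|\eta|\Theta)+\Big(b\,\partial_\eta\lambda+\frac{b-1}\eta\Big)\cD G_j(|\eta|\Theta)\\
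&+\frac{\cD G_j(|\eta|\Theta)-\cD G_j(|\eta|)}\eta\cdot
\end{align*}
The last quotient is $O(\Gamma_j+1)$, by \eqref{ftc} and the two bounds for $\cD^2G_j$. Thus $|\partial_\eta\rho|+|\partial_\xi\rho|\les\beta\Gamma_j+1$. We integrate by parts in $\eta$ in the term $\rho\tilde F''$. Then \eqref{Gint} shows that the first two terms are $O(N)$ in $L^2$.

By \eqref{b} and \eqref{lambda}, the third integrand equals
$$
\eps^2\,\cD G_j(|\eta|\Theta)\,\frac{b\,\omega\tilde F}{\Theta^2}\cdot\frac{\tilde q'-q'}\eta
$$
up to a term which is $O(\beta\Gamma_j)$ in $L^2_\xi$. The function $b\,\omega\tilde F/\Theta^2$ is bounded and $1/2$-H\"older in $\eta$, uniformly in $\xi$. By \eqref{G}, the coefficient of $(\tilde q'-q')/\eta$ is therefore $h(\xi)+O(|\eta|^{1/2})$, with $|h|\les\eps$. The error gives an integral which converges absolutely in $L^2$. The main part gives $h$ times a truncated Hilbert transform of $q'$. Both are $O(1)$ in $L^2$.
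\end{proof}

The operators $T_j$ are smoothing, so they are not close to the identity in norm. The next statement is the substitute that we use.

\begin{corollary}\label{C:inv}
Set $\delta_0=1/N$ and $\delta_1=\eps^{1/4}$. With the notation of Proposition~\ref{P:layer}, for $f\in w\cH^1$ and $g\in w\cH^2$ define
$$
E_j(f,g)=\big(M_j(D)^{-1}-1\big)(g/w)-M_j(D)^{-1}\cR_j(f/w).
$$
Then $\|E_j(f,g)\|_1\les\delta_j\big(\|f/w\|_1+\|g/w\|_2\big)$, and
\begin{equation}\label{Eid}
M_j(D)\Big(\frac{f-g}w-E_j(f,g)\Big)=\frac{T_jf-g}w\cdot
\end{equation}
In particular, $T_jf=g$ if and only if $(f-g)/w=E_j(f,g)$.
\end{corollary}

\begin{proof}
The identity is immediate. If $|k|\le\eps^{-3/4}$, then $M_j\gtrsim1$, $|M_0-1|\les\log(2+|k|)/N$ and $|M_1-1|\les\eps\langle k\rangle$. Otherwise $1/M_j\les N(1+\eps|k|)\les\eps^{1/2}|k|$. So for all $k$,
$$
1/M_j\les1+\eps^{1/2}|k|,\qquad |1/M_j-1|\les\delta_j\langle k\rangle .
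$$
The estimate follows from Proposition~\ref{P:layer}, since $\eps^{1/2}N\les\delta_j$.
\end{proof}

\subsection{The slender system}
Given $e=(e_0,e_1)\in\cH^1\times\cH^1$, consider
\begin{equation}\label{ODE}
\sigma=P+w_1e_0,\qquad P'=\frac Ya+w_1e_1,\qquad Y'=\kappa a\sigma,
\end{equation}
where $a$, $Z$, $\sigma=a^2-Za'$ and $w_1$ are all determined by $q$. For $e=0$ and $\kappa=0$, it is solved by the hyperboloid $a=\cosh$, with $P=1$ and $Y=0$.

\begin{lemma}\label{L:ODE}
There is $r_1>0$ such that, if $|\tau|\le r_1$ and $\|e\|_1\le r_1$, then \eqref{ODE} has a solution $(q,P,Y,\kappa)$ with $q$ admissible, $q(0)=\tau$, $q'(0)=1+\tau^2/2$, and
\begin{equation}\label{ODEest}
|\kappa-2\tau^2|\les\|e\|_1,\qquad \Big\|\frac{P-1}{w_1}\Big\|_2+\Big\|\frac Y{aw_1}\Big\|_2\les|\tau|+\|e\|_1 .
\end{equation}
If $\tau$ is fixed and $e^{(m)}\rightharpoonup e$ weakly in this ball, then the corresponding solutions converge to that of $e$, locally uniformly in $\Pi$.
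\end{lemma}

\begin{proof}
We take $v=(Z/a)'$ as the unknown, in the space $\cV=\cosh^{-1}\cdot\,\cH^1$; here negative powers of $\cosh$ denote reciprocals. Let $v_0=\cosh^{-2}$. For $v$ close to $v_0$ with $v(0)=1$, set
$$
h=\int_0^\xi v,\qquad q=\frac{1-v}h\cdot
$$
Division by $\tanh$ is bounded from $\{f\in\cB:f(0)=0\}$ to $\cB$, by Cauchy's estimates near $0$. Hence $h/\tanh$ is close to $1$ in $\cB$, and $q\in\cB$ is admissible and depends analytically on $v$. Since $(ah)'=a(qh+v)=a$, we have $Z=ah$ and $\sigma=a^2v$. We look for
$$
v=v_0-\tau\xi v_0+v_1,\qquad v_1\in\cV_3:=\{f\in\cV:f=O(\xi^3)\text{ at }0\}.
$$
Then $v=1-\tau\xi-\xi^2+O(\xi^3)$, which gives the stated values of $q(0)$ and $q'(0)$.

Given also numbers $P_0,Y_0$ and a small $\kappa$, define $P,Y$ by the linear system
$$
P=P_0+\int_0^\xi\Big(\frac Ya+w_1e_1\Big),\qquad Y=Y_0+\kappa\int_0^\xi a(P+w_1e_0).
$$
By Lemma~\ref{L:Hardy} and a Neumann series, it has a unique solution with $P/w_1$ and $Y/(aw_1)$ in $\cH^2$. It remains to solve, in $\cV$,
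$$
\Phi(v_1,P_0,Y_0,\kappa;\tau,e):=v-a^{-2}(P+w_1e_0)=0 .
$$
The maps $P/w_1$, $Y/(aw_1)$ and $\Phi$ are analytic near $(0,1,0,0;0,0)$. Indeed, they extend to a neighborhood in the complexified spaces, where they are bounded by the same estimates and are holomorphic after evaluation at any point of $\Pi$.

At this point $\Phi=0$, and the differential in the first four variables is
$$
(\dot v,\dot P_0,\dot Y_0,\dot\kappa)\mapsto\dot v+2v_0\int_0^\xi\dot q-v_0\dot P,
$$
where
$$
\dot q=-\frac{\dot v}{\tanh}-\int_0^\xi\dot v,\qquad \dot P=\dot P_0+\int_0^\xi\frac{\dot Y_0+\dot\kappa\sinh}{\cosh}\cdot
$$
The map $\dot v\mapsto v_0\int_0^\xi\dot q$ is bounded into $\cosh^{-3/2}\cdot\,\cH^2$, so it is compact into $\cV$. As $\cV_3$ has codimension three, the differential is Fredholm of index zero.

Consider an element of its kernel. Both $\dot v$ and $\int_0^\xi\dot q$ are $O(\xi^3)$, hence so is $\dot P$. This forces $\dot P_0=\dot Y_0=\dot\kappa=0$. If $\dot v=c\,\xi^m+O(\xi^{m+1})$ with $m\ge3$, the equation then gives $c(1-2/m)=0$. So $\dot v=0$, and the differential is invertible.

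The implicit function theorem now provides a solution, unique in a fixed closed ball and analytic in $(\tau,e)$. This gives the second estimate in \eqref{ODEest}. For the first one, differentiate $\sigma=a^2-Za'$:
$$
\sigma'=aa'-Za'',\qquad \sigma''=(a')^2-Za''' .
$$
Thus $\sigma(0)=1$, $\sigma'(0)=\tau$ and $\sigma''(0)=\tau^2$. When $e=0$ we have $\sigma=P$, so $Y(0)=\tau$ and $\sigma''(0)=\kappa-\tau^2$. Hence $\kappa=2\tau^2$ in this case, and the first estimate follows.

Finally, let $e^{(m)}\rightharpoonup e$. Along a subsequence the unknowns converge weakly in the closed ball, hence locally uniformly in $\Pi$. The equations pass to the limit, and uniqueness identifies the limit.
\end{proof}

The relation $\kappa=2\tau^2$ is the solvability condition mentioned in the introduction. By \eqref{IE}, a finite viscosity ratio requires $\kappa>0$, and this is why we take $\tau\ne0$.

\subsection{Solution of the integral equations}

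\begin{proposition}\label{P:exist}
For each small $\tau_0>0$ there is $\Lambda_0$ with the following property. If $\Lambda\ge\Lambda_0$ and $\tau\in[\tau_0/2,\tau_0]$, then for some $e$ with $\|e\|_1\le\tau^2$, the solution given by Lemma~\ref{L:ODE} satisfies \eqref{IE}. Moreover $\kappa\in[\tau^2,3\tau^2]$ and $\eps\asymp\tau^{-1}(\Lambda\log\Lambda)^{-1/2}$.
\end{proposition}

\begin{proof}
Let $\mathcal K=\{e:\|e\|_1\le c\tau^2\}$, where $c\le1$ is so small that $\kappa\in[\tau^2,3\tau^2]$ on $\mathcal K$. For $e\in\mathcal K$, define $\eps$ as the small root of the last equation in \eqref{IE}. It depends continuously on $\kappa$ and has the stated size for large $\Lambda$. With this $\eps$ and with $L=1$, set
$$
E(e)=\big(E_0(\sigma,P),\,E_1(P',Y/a)\big).
$$
By Corollary~\ref{C:inv} and \eqref{ODEest}, $\|E(e)\|_1\les1/N$. So $E$ maps $\mathcal K$ into itself if $\Lambda$ is large.

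The set $\mathcal K$ is convex, and it is compact and metrizable for the weak topology. Let us check that $E$ is weakly continuous. Suppose that $e^{(m)}\rightharpoonup e$. By Lemma~\ref{L:ODE}, the numbers $\eps^{(m)}$ converge to $\eps>0$, so the symbols $M_j$ converge uniformly. The right-hand side of \eqref{Eid} converges pointwise on $\R$, by the kernel bounds above and dominated convergence. Since $M_j(D)$ is injective, every weak limit point of $E(e^{(m)})$ equals $E(e)$.

The Schauder--Tychonoff theorem gives a fixed point of $E$. By \eqref{ODE} and Corollary~\ref{C:inv}, it satisfies $T_0^1\sigma=P$ and $T_1P'=Y/a$.
\end{proof}

\subsection{The Rayleigh--Taylor condition}\label{S:RT}
In view of \eqref{geom}, we must prove that $\sigma>0$ on $\R$. We measure the size of $\sigma$ at the scale $L\ge1$, on both ends together, by
$$
S(L)=\|\sigma/w_L\|_1 .
$$
Comparing the weights, we find
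\begin{equation}\label{slow}
S(L')\les\max\{L/L',L'/L\}^{1/4}S(L),\qquad S(1)\asymp1 .
\end{equation}

\begin{proposition}\label{P:RT}
If $\tau_0$ is small enough and $\Lambda_0$ is large enough, the solution given by Proposition~\ref{P:exist} satisfies, for all real $x$,
$$
\sigma(x)\ge\frac12,\qquad N^{-1}S(1+a(x))\les\sigma(x)\les S(1+a(x)).
$$
\end{proposition}

\begin{proof}
The upper bound follows from $\cH^1\subset L^\infty$. We write $S=S(L)$ and $x_\pm=x_\pm(L)$.

\smallskip
\emph{Step 1: estimates at the scale $L\ge1$.} We have $|Y(0)|\les\tau$, $\kappa\les\tau^2$ and $L^{-1/4}\les S$. So Lemma~\ref{L:Hardy} gives $\|Y/(aw_L)\|_2\les\tau S$. Apply Corollary~\ref{C:inv}, with the weight $w_L$, to $T_1P'=Y/a$. After absorbing the term containing $P'$, we get
\begin{equation}\label{loc1}
\Big\|\frac{P'-Y/a}{w_L}\Big\|_1\les\eps^{1/4}S,\qquad \Big\|\frac{P'}{w_L}\Big\|_1\les\tau S .
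\end{equation}
Let $P_L=T_0^L\sigma$. It differs from $P$ by a constant, so
$$
\|P_L/w_L\|_2\les\|P_L/w_L\|_1+\|P'/w_L\|_1\les S+\|(\sigma-P_L)/w_L\|_1 .
$$
A second use of Corollary~\ref{C:inv} yields
\begin{equation}\label{loc0}
\Big\|\frac{\sigma-P_L}{w_L}\Big\|_1\les\frac SN\cdot
\end{equation}
For $L\ge2$, apply Lemma~\ref{L:Hardy}~$ii)$ to $P_L$. With \eqref{loc1} and \eqref{loc0}, it gives $S\les|\sigma(x_-)|+|\sigma(x_+)|+(\tau+1/N)S$. Hence
\begin{equation}\label{Harnack}
S\les|\sigma(x_-)|+|\sigma(x_+)| .
\end{equation}

\smallskip
\emph{Step 2: a lower bound.} Let $L\ge2$ be such that $\sigma\ge0$ on $[x_-,x_+]$, and set $J=\int_{x_-}^{x_+}\sigma\dd x$. We have
$$
P_L-P=\frac1{2N}\int_\R\Big(\frac1{d_1}-\frac1{d_L}\Big)a\sigma\dd x,
$$
where now $d_L^2=L^2+Z(x)^2+\eps^2a(x)^2$. The factor $a(1/d_1-1/d_L)$ is bounded below by a positive constant where $a\le L$, and it is $O(L^2/a^2)$ where $a\ge L$. Since $|\sigma|\les Sw_L$, \eqref{loc0} gives absolute constants $c_1,C_1>0$ such that
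\begin{equation}\label{low1}
\sigma(x_\pm)\ge P(x_\pm)+\frac{c_1J-C_1S}N\cdot
\end{equation}

On $[x_-(2),x_+(2)]$ we have $P\ge1-C\tau$, by \eqref{ODEest}. The function $Y$ is non-decreasing on $[x_-,x_+]$. So, by \eqref{loc1}, for $x$ between $x_\pm(2)$ and $x_\pm$,
$$
\pm P'(x)\ge-\frac{|Y(0)|}{a(x)}-C\eps^{1/4}S(a(x)).
$$
By \eqref{Harnack} and \eqref{adm}, the integral of $S(a(x))$ over these two intervals is $O(J)$. As $1/a$ is integrable, we obtain for small $\tau$
\begin{equation}\label{low2}
P(x_\pm)\ge\frac12-C\eps^{1/4}J .
\end{equation}

\smallskip
\emph{Step 3: $J$ dominates $S$.} Let $L_0\ge2$, and assume in addition that $L\ge2L_0$. By \eqref{Harnack}, we may choose the sign so that $\sigma(x_\pm)\gtrsim S$. The interval between $x_\pm(L/L_0)$ and $x_\pm$ has length at least $\frac12\log L_0$. On it, \eqref{loc1} and \eqref{loc0} give
$$
|\sigma-\sigma(x_\pm)|\le C(L_0)(\tau+1/N)S .
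$$
Hence $J\gtrsim S\log L_0$, provided that $\tau$ and $1/N$ are small in terms of $L_0$. We fix the absolute constant $L_0$ so that this implies $C_1S\le c_1J/2$. We then fix $\tau_0$, and finally $\Lambda_0$. Since $\eps^{1/4}\ll1/N$, \eqref{low1} and \eqref{low2} give
\begin{equation}\label{low3}
\sigma(x_\pm)\ge\frac12+\frac{c_1J}{4N}\ge\frac12+\frac{C_1S}{2N}
\end{equation}
for both signs.

\smallskip
\emph{Step 4: conclusion.} On $\{a\le2L_0\}$, \eqref{ODE} and \eqref{ODEest} give $|\sigma-1|\les\tau L_0^{1/4}$, so the proposition holds there. Suppose that $\sigma$ vanishes somewhere, and let $L>2L_0$ be the least value of $a$ on its zero set. Then $\sigma\ge0$ on $[x_-,x_+]$ and $\sigma$ vanishes at an endpoint, which contradicts \eqref{low3}. So $\sigma>0$ on $\R$, and \eqref{low3} holds for every $L\ge2L_0$.
\end{proof}

\subsection{Construction of the profile}\label{S:back}
From now on $\Lambda$ and the solution of \eqref{IE} are fixed, and constants may depend on them. Let $\gamma=1-1/\Lambda$. Denote by $\partial_s$ the arclength derivative along the meridian, in the direction of increasing $z$, and by $e_\theta$ the azimuthal unit vector. For a density $g$ on $\Sigma$, write
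$$
\mathcal S g(X)=\frac1{4\pi}\int_\Sigma\Big(\frac1{|X-X'|}-\frac1{\langle X'\rangle}\Big)g(X')\dd S(X').
$$
We define
$$
\phi=\gamma\,\mathcal S(X\cdot n),\qquad A=(\Lambda-1)\,\mathcal S(\partial_s\phi\;e_\theta),\qquad W=\curl A .
$$
By symmetry $A=(\psi/r)e_\theta$ for a function $\psi(r,z)$, and $\dv A=0$. From \eqref{geom} and \eqref{IE} we get, on $\Sigma$,
\begin{equation}\label{traces}
\phi=\gamma\eps^2NP,\qquad \psi=\frac{(\Lambda-1)\gamma}2\,\eps^4N\,a\,T_1P'=\frac{\eps^2Y}\kappa\cdot
\end{equation}

We use the classical properties of single-layer potentials on smooth surfaces \cite[Chapter II]{Mir}: the jump relations, the smoothness up to the surface for smooth densities, and the bound of the gradient by the $C^1$ norm of a compactly supported density. They give
\begin{equation}\label{grad}
|\nabla\phi(X)|+|W(X)|\les\frac{S(\langle X\rangle)}{\langle X\rangle}\les\langle X\rangle^{-3/4}.
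\end{equation}
Indeed, let $L=\langle X\rangle$. By \eqref{loc1} and Cauchy's estimates, the densities $X\cdot n$ and $\partial_s\phi$ and their $\xi$-derivatives are $O(S(L)w_L/a)$. After a dilation by $1/L$, the part of $\Sigma$ where $a\asymp L$ is smooth uniformly in $L$. Cut off smoothly, it contributes $O(S(L)/L)$. The rest contributes at most a constant times
$$
S(L)\int_\R\frac{aw_L}{(a+L)^2}\dd x\les\frac{S(L)}L\cdot
$$

\begin{lemma}\label{L:same}
One has $W=\mu^{-1}\nabla\phi$, and $W\cdot n=-X\cdot n$ on $\Sigma$.
\end{lemma}

\begin{proof}
The normal component of $W$ is continuous across $\Sigma$. By \eqref{traces},
$$
W\cdot n\dd S=-\mathrm d\psi\dd\theta=-\eps^2a\sigma\dd\xi\dd\theta=-X\cdot n\dd S .
$$
The jump relations state that $W_i-W_o$ is $\Lambda-1$ times the tangential gradient of $\phi$, and that $\partial_n\phi_o-\partial_n\phi_i=-\gamma X\cdot n$. By the first one, $W-\mu^{-1}\nabla\phi$ is curl-free in $\R^3$. It is therefore the gradient of an axisymmetric Lipschitz function $\chi$, harmonic off $\Sigma$. By the second one,
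$$
\partial_n\chi_o=-\Lambda^{-1}X\cdot n-\partial_n\phi_i=\Lambda^{-1}\partial_n\chi_i .
$$
Thus $\dv(\mu\nabla\chi)=0$ in $\R^3$. We have to show that $\chi$ is constant.

On a large sphere $|X|=\varrho$, the inner fluid occupies two polar caps. Let $\vartheta$ be the colatitude. The weight $m=\mu\sin\vartheta$ increases from each pole to the equator. Hence, for $\vartheta<\pi/2$,
$$
m(\vartheta)\,|\chi(\vartheta)-\chi(\pi/2)|^2\le\Big(\frac\pi2-\vartheta\Big)\int_0^{\pi/2}m\,|\partial_\vartheta\chi|^2,
$$
and similarly for $\vartheta>\pi/2$. Integrating, we get
$$
\int_0^\pi m\,|\chi-\chi(\pi/2)|^2\le\frac{\pi^2}8\int_0^\pi m\,|\partial_\vartheta\chi|^2 .
$$
So the energy $\mathcal E(\varrho)=\int_{|X|<\varrho}\mu|\nabla\chi|^2$ satisfies
$$
\mathcal E(\varrho)=\int_{|X|=\varrho}\mu\big(\chi-\chi(\pi/2)\big)\partial_\varrho\chi\le\frac\pi{2\sqrt8}\,\varrho\,\mathcal E'(\varrho)\le\frac35\,\varrho\,\mathcal E'(\varrho).
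$$
Thus $\varrho^{-5/3}\mathcal E(\varrho)$ is non-decreasing for large $\varrho$. But $\mathcal E(\varrho)=O(\varrho^{3/2})$ by \eqref{grad}, so $\mathcal E=0$.
\end{proof}

Lemma~\ref{L:same} and \eqref{grad} show that $(\Sigma,\phi)$ is a profile, with $U=W$. The other assertions of Theorem~\ref{T2} follow from \eqref{geom}, Lemma~\ref{L:ODE} and Proposition~\ref{P:RT}.

\subsection{The pinch-off}
We now prove Theorem~\ref{main}. Regard $\sigma$ as a function of $z$, and set $Q(\zeta)=\int_{-\zeta}^\zeta\sigma\dd z$. By Proposition~\ref{P:RT} and \eqref{slow}, for $\zeta\ge1$,
$$
Q(\zeta)\asymp\zeta S(\zeta),\qquad 1\les S(\zeta)\les\zeta^{1/4}.
$$
We use \eqref{ansatz} with $\ell$ defined by
$$
\dot\ell=-\frac1{\ell^2Q(1/\ell)},\qquad \ell(0)=1 .
$$
Then $\ell$ vanishes at a finite time $T$, and
\begin{equation}\label{time}
T-t=\int_0^{\ell(t)}s^2Q(1/s)\dd s .
\end{equation}
Let $\Psi(t,z)$ be the upward flux of the inner fluid through the plane of height $z$. By \eqref{traces}, it increases with $z$, and
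\begin{equation}\label{flux}
\Psi(t,\zeta)-\Psi(t,-\zeta)=2\pi\eps^2\,\frac{Q(\zeta/\ell)}{Q(1/\ell)}\cdot
\end{equation}
Taking $\zeta=1$, we see that the inner fluid leaves the slab $\{|z|<1\}$ at the constant rate $2\pi\eps^2$.

\smallskip
\emph{The interface.} Statement $ii)$ follows from $|R'|\le2\eps$ and Proposition~\ref{P:exist}. The function $h=Z/a$ satisfies $0<h'=\sigma/a^2\les a^{-7/4}$. So it has limits $h_-<0<h_+$ at $\mp\infty$ respectively, and $|h-h_\pm|\les a^{-7/4}$ for $\pm x\ge0$. With $c_\pm=\eps/|h_\pm|$, the difference
$$
R-c_\pm|z|=\eps a(1-h/h_\pm)
$$
is positive and bounded for $\pm z\ge0$. Hence $0<f(t,z)-c_\pm|z|\les\ell(t)$.

\smallskip
\emph{Uniform bounds.} Put $\delta=(\ell^2+|X|^2)^{1/2}$. We have $|\dot\ell|\asymp1/(\ell S(1/\ell))$. On the profile, $X\cdot n\asymp\sigma/a\asymp S(\langle X\rangle)/\langle X\rangle$. With \eqref{grad}, this gives
$$
|u(t,X)|\les\frac{S(\delta/\ell)}{\delta\,S(1/\ell)}\quad\text{in }\R^3,\qquad \mathfrak a(t,X)\asymp\frac{S(\delta/\ell)}{\delta\,S(1/\ell)}\quad\text{on }\Sigma(t).
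$$
Now $\delta\ge|X|$ everywhere, and $\delta\asymp|X|$ on $\Sigma(t)$. So \eqref{slow} gives $iii)$ and the bound in $iv)$.

\smallskip
\emph{The limiting flow.} Normalize $p$ to vanish at a fixed point other than the origin. By the bound in $iv)$, any sequence of times tending to $T$ has a subsequence along which $p$ converges, locally uniformly in $\R^3\setminus\{0\}$, to an axisymmetric function $p_*$. The gradients converge locally uniformly off the double cone, because the functions are harmonic there. Let $\mu_*$ be the limiting viscosity, which depends only on $\vartheta$. Then
$$
\dv(\mu_*^{-1}\nabla p_*)=0\quad\text{in }\R^3\setminus\{0\},\qquad |p_*|\les|X|^{-1/4}+|X|^{1/4}.
$$
The fluxes converge for $z\ne0$ to the flux $\Psi_*$ of the limit, which is non-decreasing.

Let $g_0,g_1,\dots$ be the bounded eigenfunctions of
$$
-\big(\mu_*^{-1}\sin\vartheta\;g'\big)'=\nu(\nu+1)\,\mu_*^{-1}\sin\vartheta\;g\qquad\text{on }(0,\pi),
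$$
with exponents $0=\nu_0<\nu_1<\cdots$. By Sturm's oscillation theorem, $g_m$ has exactly $m$ zeros. The coefficient of $g_m$ in the expansion of $p_*$ is a combination of $|X|^{\nu_m}$ and $|X|^{-1-\nu_m}$. The bound on $p_*$ leaves only the terms $|X|^{\nu_m}g_m$ with $\nu_m\le1/4$.

Suppose that $0<\nu_m\le1/4$. In each polar cap, $g_m$ is a non-zero multiple of the Legendre function of degree $\nu_m$ of $|\cos\vartheta|$. This function is positive and strictly decreases away from the pole. Between the caps, $g_m$ solves Legendre's equation of degree less than one, so comparison with $\cos\vartheta$ shows that it has at most two zeros. Therefore $m\le2$, and
$$
p_*=A_0+A_1|X|^{\nu_1}g_1+A_2|X|^{\nu_2}g_2 .
$$
The function $g_1$ has opposite signs in the two caps. So its contributions to $\partial_z\Psi_*$ have opposite signs for $z>0$ and for $z<0$, and they dominate near $z=0$ unless $A_1=0$. Since $\partial_z\Psi_*\ge0$, we have $A_1=0$. The relation $\Psi_*(1)-\Psi_*(-1)=2\pi\eps^2$ then determines $A_2$ and shows that $A_2\neq0$.

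The limiting velocity is thus independent of the subsequence. It is homogeneous of degree $\nu-1$, with $\nu=\nu_2\in(0,1/4]$. This completes the proof of $iv)$.

Finally, \eqref{flux} with $\zeta=2$ shows that $Q(2s)/Q(s)\to2^{1+\nu}$ as $s\to\infty$. As $Q$ is increasing, $Q(s)=s^{1+\nu+o(1)}$. By \eqref{time}, $T-t=\ell^{2-\nu+o(1)}$. This proves $i)$, and with it Theorem~\ref{main}.

\end{document}
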